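\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\pf}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill $\Box$\par\medskip}
\newcommand{\head}[1]{\bigskip\begin{center}{\large #1}\end{center}}
\newcommand{\para}[2]{\par\bigskip\noindent{\bf #1.} #2\par\medskip}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1.} {\em #2}\par\medskip}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
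\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\perf}{\mathrm{pf}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fib}{\operatorname{fib}}

\begin{document}

\title{Serre--Tate theory for K3 surfaces of finite height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be any prime. To a K3 surface of finite height over a ring in which
$p$ is nilpotent we attach its formal Brauer group $\Phi$, a $p$-adic lattice,
and a torsor under a Heisenberg group scheme. We show that lifting the surface
along a nilpotent thickening is the same as lifting these data. This determines
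the whole mixed characteristic deformation space of a non-supersingular K3
surface over a perfect field: it is an explicit torsor under $\wedge^2\Phi$ over
the deformation space of the enlarged formal Brauer group. In particular, the
$p$-divisible formal group $\cM^{\circ\circ}$ found by J.-D. Yu is $\wedge^2\Phi$.
\end{abstract}

\head{1. Introduction}

In this paper $p$ is an arbitrary prime; $p=2$ is allowed. We write $k$ for a
perfect field of characteristic $p$ and $W$ for its Witt ring.

Take a K3 surface $X/k$ of height $h<\infty$, so that $h\le 10$. It has a formal
Brauer group $\Phi$ and an enlarged formal Brauer group $\Psi$ (\cite{AM}). Put
$L=T_p(\Psi^{et})$; this is a lattice of rank $22-2h$. Denote by $\cM$,
$\cD_{\le1}$ and $\cD_{<1}$ the deformation functors of $X$, $\Psi$ and $\Phi$
on artinian local {\em $W$-algebras} with residue field $k$. They are related by
\[ \cM \xrightarrow{\ \alpha\ } \cD_{\le1} \xrightarrow{\ \beta\ } \cD_{<1}. \]
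Let $\cM^{\circ\circ}$, $\cM^\circ$ and $\cD^\circ_{\le 1}$ be the fibers of
$\alpha$, $\beta\alpha$ and $\beta$ over the closed points. These three are
formal schemes over $k$.

For $h=1$ the map $\alpha$ is an isomorphism (\cite{N}). For general $h$ and odd
$p$, Yu \cite{Y} proved that $\cM^{\circ\circ}$ is a $p$-divisible formal group of
dimension $h-1$ and slope $2/h$. He asked for its Dieudonn\'e module, and
sketched a relation between $\cM^\circ$ and a biextension
(\cite{Y}, \S\S4.3, 4.4).

Our purpose is to describe the whole of $\cM$, and more generally the liftings
of K3 surfaces over any base. From $\Phi$ and $L$ we build a Heisenberg group
scheme
\[ 1\to T_p(\wedge^2\Phi)\to N\to T_p\Phi\otimes L\to 1 \]
and its rational form $\tilde N$. The results are the following.

\begin{itemize}
\item[(A)] Let $R$ be any ring in which $p$ is nilpotent. A K3 surface over $R$
whose geometric fibers have height $h$ has a canonical $N$-torsor $P$. Its
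liftings along a nilpotent thickening of $R$ are equivalent to those of the
triple $(\Phi,L,P)$ (Theorem 4.3).

\item[(B)] There is a canonical isomorphism $\cM\simeq\tilde N/N$ over the
Lubin--Tate space $\cD_{<1}$. Hence $\alpha$ is a torsor under the exterior
square of the universal formal group (Theorem 5.1). The torsor is given by an
explicit formula in one biextension and the quadratic form of $L$
(Proposition 5.2). Its closed fiber is $\cM^{\circ\circ}\simeq\wedge^2\Phi$,
which answers Yu's question.

\item[(C)] The group $N$ cannot be replaced by a commutative one. For $h\ge2$
and $k=\bar k$, the addition of $\cD^\circ_{\le1}$ has no lifting to $\cM^\circ$
compatible with the action of $O(L)$ (Proposition 5.3).
\end{itemize}

Since \cite{Y}, completions of central leaves in characteristic $p$ have been
described as quotients of unipotent groups. This was done by Chai and Oort (see
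\cite{C}) and, for Shimura varieties of Hodge type at odd primes, by D'Addezio
and van Hoften \cite{DvH}, building on \cite{CS} and \cite{Ki}. Through the
Kuga--Satake construction this covers the polarized analogue of $\cM^\circ$ when
$p$ is odd and prime to the degree. The shape $\tilde N/N$ of our answer is taken
from these works. In mixed characteristic, Serre--Tate structures are known at
$\mu$-ordinary points (\cite{Mo}, \cite{SZ}, \cite{MY}), which here means $h=1$.
At Hodge--Newton decomposable points, the lifting of the filtration is studied
in \cite{Ho}, and generic fibers at infinite level in \cite{Ha}. For odd $p$,
deformations of K3 surfaces over artinian rings are classified by displays
(\cite{LZ}, \cite{La}). What we add is a description by $p$-divisible groups
that includes the directions transverse to the leaf and the direction of $p$.
It needs no polarization and no hypothesis on $p$ or on the base.

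As pointed out in \cite{Y}, the part of $H^2_{cris}$ of slope greater than one
does not come from a $p$-divisible group. We get around this by looking at the
{\em splittings} of the slope filtration that respect the quadratic form. They
form a torsor under a unipotent group, both of whose graded pieces do come from
$p$-divisible groups. To do this integrally we replace crystals by prismatic
$F$-gauges. The results we quote from that theory are listed in \S2.1.

\head{2. Heisenberg triples}

The letters $R$, $R'$, $C$ denote rings in which $p$ is nilpotent, and $\kappa$
denotes an algebraically closed field of characteristic $p$. Torsors are right
torsors for the fpqc topology. For a $p$-divisible group $G$ we use the sheaves
$T_pG=\varprojlim G[p^n]$ and $V_pG=T_pG[1/p]$. Then $V_pG/T_pG=G$, and
\begin{equation}
V_pG(C)=V_pG(C/I)\quad\text{for every nilpotent ideal } I\subset C
\end{equation}
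(\cite{SW}, Prop.~3.1.3).

\para{2.1}{$F$-gauges.}

Drinfeld and Bhatt--Lurie attach to a $p$-complete ring $S$ derived $p$-adic
formal stacks $S^\Prism$, $S^\cN$, $S^\syn$, and likewise to a $p$-adic formal
algebraic space. The last is obtained from $S^\cN$ by gluing two open copies of
$S^\Prism$. See \cite{B} and \cite{GM}, \S6. An {\em $F$-gauge} over $S$ will
mean a vector bundle on $S^\syn$. It has an underlying prismatic $F$-crystal and
a de Rham realization with a Hodge filtration. If $pS=0$, the de Rham realization
is the value on $S$ of a crystal.

A geometric point $\kappa$ gives a {\em Hodge point} $B\GG_{m,\kappa}\to S^\syn$.
The grading of the fiber there defines the {\em weights} of an $F$-gauge, and
its $F$-isocrystal over $\kappa$ defines the {\em slopes}. We normalize so that
the Breuil--Kisin twist $\cO\{1\}$ has weight $1$ and slope $-1$. We use the
following facts.

\begin{itemize}
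\item[(F1)] (\cite{GM}, \S6.) A point of $S^\cN$ is a point of $\ZZ_p^\cN$ together
with a map from $S$ to the value of the ring stack $\GG_a^\cN$ at that point.
The constructions commute with Tor-independent fiber products and take
quasisyntomic covers to flat covers. If $S$ is semiperfectoid, $S^\cN$ is the Rees
stack of the Nygaard filtration on the initial prism $\Prism_S$, and
quasisyntomic covers of such rings induce faithfully flat maps. In this case an
$F$-gauge $\cE$ gives a filtered $\Prism_S$-module $\Fil^\bullet E$ with a
semilinear map $\varphi:\Fil^0E\to E$, and
$R\Gamma(S^\syn,\cE)=\fib(\varphi-\mathrm{can}:\Fil^0E\to E)$.

\item[(F2)] (\cite{B}, \cite{GL}, \cite{MM}.) If $f:\fX\to\Spec R$ is a smooth proper
algebraic space, then $Rf^\syn_*\cO$ is a perfect complex whose formation commutes
with base change. Its realizations are the relative prismatic, crystalline and
Hodge-filtered de Rham cohomology of $\fX$, with their cup products. In
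particular its fiber at a Hodge point is
$\bigoplus H^j(\fX_\kappa,\Omega^i)[-i-j]$, where $H^j(\Omega^i)$ has weight $-i$.

\item[(F3)] (\cite{BL}, \S\S7.5, 9.2; \cite{MM}, Thm.~B.) One has
$R\Gamma(\fX^\syn,\cO\{1\}/p^n)=R\Gamma_\fl(\fX,\mu_{p^n})$. Vector bundles on $\fX$
have Chern classes in $H^{2i}(\fX^\syn,\cO\{i\})$ refining the crystalline ones.

\item[(F4)] (\cite{GM}, Thms.~A, H; for exactness, \cite{MM}, Thm.~A.) There is an exact
equivalence $\cG$ from $F$-gauges over $R$ with weights in $\{0,1\}$ to
$p$-divisible groups over $R$, given by
\[ \cG(\cV)[p^n](C)=\tau^{\le0}R\Gamma(C^\syn,\cV/p^n). \]
So $T_p\cG(\cV)$ is the functor of sections of $\cV$. The height of $\cG(\cV)$ is
the rank of $\cV$, and its dimension is the multiplicity of the weight $1$. Over
a perfect field this is covariant Dieudonn\'e theory, with $V=\varphi^{-1}$. The
tensor functor $L\mapsto L\otimes\cO$ identifies lisse sheaves of free
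$\ZZ_p$-modules with $F$-gauges of weight $0$.
\end{itemize}

\para{2.2}{$F$-gauges with weights $\le0$.}

Let $R_\perf$ be the direct limit of $R/p$ along Frobenius. If $\cE$ has weights
$\le0$, then $\Fil^0E=E$ in (F1). So its restriction to $R_\perf$ gives a finite
projective $W(R_\perf)$-module $E_\perf$ with a semilinear endomorphism $\varphi$.

\stmt{Lemma}{If $\cE$ is an $F$-gauge over $R$ with weights $\le0$, then
\[ R\Gamma(R^\syn,\cE)=\fib(\varphi-1:E_\perf\to E_\perf). \]
In particular, a section of $\cE$ is zero if it is zero in the $F$-isocrystal at
every geometric point. If all slopes of $\cE$ are positive, then
$R\Gamma(R^\syn,\cE)=0$.}

\pf Adjoin to $R$ compatible $p$-power roots of $p$ and of a set of generators.
This is a quasisyntomic cover, and all terms of its \v Cech nerve are
semiperfectoid with perfection $R_\perf$. So we may assume $R$ semiperfectoid, and
the left side is $\fib(\varphi-1:E\to E)$. We may also work modulo $p$.

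The map $E\to\varphi^*E$ induces an isomorphism on $\fib(\varphi-1)$, since its
composites in both orders with the linearization $\varphi^*E\to E$ are the
Frobenius operators. Moreover $\fib(\varphi-1)$ commutes with completed colimits
(\cite{BS}, Lemma~9.2). Thus we may extend scalars to the completed perfection
of $\Prism_R$. This is the initial perfect prism over $R$, and it equals
$W(R_\perf)$ because $p$ is nilpotent in $R$.

The last two assertions follow because $R_\perf$ is reduced. For the second, note
that positive slopes give $\varphi^rE_\perf\subset pE_\perf$, where $r$ is the rank.
\qed

\para{2.3}{The groups $N$ and $\tilde N$.}

Let $\Phi=\cG(\cA)$ be a one-dimensional $p$-divisible formal group of height $h$
over $R$. The weight $1$ occurs only once in $\cA$, so $\wedge^2\cA$ again has
weights in $\{0,1\}$. Put
\[ \Theta=\wedge^2\Phi:=\cG(\wedge^2\cA). \]
This is a $p$-divisible formal group of height $h(h-1)/2$ and dimension $h-1$. The
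wedge product of sections is an alternating pairing
$T_p\Phi\times T_p\Phi\to T_p\Theta$. (Exterior powers of such groups were
constructed by Hedayatzadeh \cite{He}. We only use the definition just given.)

A {\em lattice} over $R$ is a lisse sheaf $L$ of free $\ZZ_p$-modules with a
quadratic form $q$ such that $\langle l,l'\rangle=q(l+l')-q(l)-q(l')$ is perfect.
We identify $L$ with its dual. A bilinear form $c$ on $L$ defines a pairing on
$V_p\Phi\otimes L$ with values in $V_p\Theta$:
\[ \omega_c(a\otimes l,a'\otimes l')=c(l,l')\,a\wedge a'. \]
Write $\omega$ for this pairing when $c=\langle\ ,\ \rangle$. Let $\tilde N$ be the
sheaf $(V_p\Phi\otimes L)\times V_p\Theta$ with the group law
\[ (x,z)(x',z')=\big(x+x',\ z+z'+\tfrac12\omega(x,x')\big). \]

Pro-\'etale locally, choose a basis $l_i$ of $L$ and a bilinear form $c$ with
$c(l,l)=q(l)$. Then $\omega(x,x')=\omega_c(x,x')-\omega_c(x',x)$. In the coordinate
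$z_c=z+\frac12\omega_c(x,x)$ the law becomes
\begin{equation}
(x,z_c)(x',z'_c)=\big(x+x',\ z_c+z'_c+\omega_c(x,x')\big).
\end{equation}
Any other choice of the form is $c+e$ with $e$ alternating, and for
$x=\sum x_i\otimes l_i$ we have
\begin{equation}
z_{c+e}=z_c+\sum_{i<j}e(l_i,l_j)\,x_i\wedge x_j .
\end{equation}
Hence the conditions $x\in T_p\Phi\otimes L$ and $z_c\in T_p\Theta$ define a
subgroup $N\subset\tilde N$ that does not depend on $c$. It is a flat affine group
scheme over $R$, and a central extension of $T_p\Phi\otimes L$ by $T_p\Theta$.

\medskip\noindent{\bf Definition.}
A {\em Heisenberg triple} of height $h$ over $R$ is a triple $(\Phi,L,P)$, where
$\Phi$ is as above, $L$ is a lattice of rank $22-2h$, and $P$ is an $N$-torsor.
We write $\sS_h(R)$ for the groupoid of these triples.
\medskip

The quotient $P/T_p\Theta$ is a torsor under $\Hom(L,T_p\Phi)$. Taking the sheaf of
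splittings is an equivalence from extensions of $p$-divisible groups
\begin{equation}
0\to\Phi\to\Psi\to L\otimes\QQ_p/\ZZ_p\to0
\end{equation}
to such torsors. So a triple has an associated $p$-divisible group $\Psi$, of
dimension $1$ and height $22-h$. Conversely $\Psi$ determines its formal completion
$\Phi$, the sheaf $L$, and $P/T_p\Theta$.

\para{2.4}{Lifting torsors.}

\stmt{Lemma}{Let $R'\to R$ be surjective with nilpotent kernel. Let
$(\Pi,\tilde\Pi)$ be a pair $(N,\tilde N)$ or $(T_pG,V_pG)$ over $R'$.
An automorphism of a $\Pi$-torsor that is trivial over $R$ is trivial.
Taking fibers of $\tilde\Pi\to\tilde\Pi/\Pi$ gives a bijection from the set of
points of $(\tilde\Pi/\Pi)(R')$ reducing to the origin over $R$ to the set of
isomorphism classes of $\Pi$-torsors over $R'$ with a section over $R$.}

\pf By (1) and descent, a $\tilde\Pi$-torsor has the same sections over an
$R'$-algebra $C$ as over $C\otimes_{R'}R$. A $\Pi$-torsor $Q$ embeds in the induced
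$\tilde\Pi$-torsor $\tilde Q$, which gives the first assertion. A section of $Q$
over $R$ lifts uniquely to a section of $\tilde Q$. This identifies $\tilde Q$ with
$\tilde\Pi$, and $Q$ with a coset of $\Pi$ that is trivial over $R$. That is the
inverse bijection.
\qed

\head{3. The $F$-gauge of a versal family}

A K3 surface over $R$ is a smooth proper algebraic space whose geometric fibers
are K3 surfaces. Let $\sK_h(R)$ be the groupoid of those whose geometric fibers
have height $h$. This condition ignores nilpotents, so $\sK_h$ contains all
infinitesimal deformations of its objects.

For $\fX\in\sK_h(R)$ the tangent sheaf has cohomology only in degree one, and
$H^1(\fX,T_{\fX/R})$ is projective of rank $20$ (see \cite{D}, \S1). So liftings
along a square-zero thickening with ideal $I$ exist, have no automorphisms, and
form a torsor under $H^1(\fX,T_{\fX/R})\otimes I$.

In general $R^\syn$ is a derived stack, and one cannot divide by $2$ on it. We
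therefore make our constructions over formally smooth bases and pull them back.

\para{3.1}{Charts.}

A {\em chart} is a formally smooth morphism $Z\to\sK_h$, where $Z$ is a locally
noetherian formal scheme over $\Spf\ZZ_p$ whose reduced subscheme is locally of
finite type over $\FF_p$. Such a $Z$ is formally smooth over $\ZZ_p$.

\stmt{Lemma}{Every object of $\sK_h(R)$ is pulled back from a chart. A fiber
product of charts over $\sK_h$ is a chart.}

\pf Having height $h$ is a constructible condition, so we may assume that $R$ is a
quotient of $\ZZ[x_1,\dots,x_r]$. Generators $e_1,\dots,e_m$ of $H^1(\fX,T_{\fX/R})$
define a deformation over $R[y_1,\dots,y_m]/(y)^2$. Let $S$ be the completion of
$\ZZ[x,y]$ along the kernel of the map to this ring. The deformation lifts step by
step to $\Spf S$. Its Kodaira--Spencer map is surjective by Nakayama's lemma, so
$\Spf S\to\sK_h$ is formally smooth.

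The fiber product of $Z$ and $Z'$ is the Isom functor of two families over
$Z\times Z'$. This functor is a separated unramified algebraic space over each
subscheme of definition, hence a scheme locally of finite type. The fiber product
is formally smooth over $Z$, hence over $\sK_h$.
\qed

\para{3.2}{Flatness.}

Until the end of \S4.2, $Z=\Spf S$ is a connected affine chart with largest ideal
of definition $J$. We take it small enough that its continuous differentials have
a basis $dx_1,\dots,dx_r$. Then $S$ is flat over $\ZZ_p$, and $S/p$ is a regular
domain with $p$-basis $(x_i)$. Put $Z^\syn=\varinjlim\,(S/J^n)^\syn$, and define
$Z^\cN$ in the same way. By passage to the limit, Lemma 2.2 holds for $F$-gauges
over $Z$, with the perfect ring $(S/J)_\perf$.

Let $B=S[[v]]$ and $d=v-p$. With the Frobenius lift $x_i\mapsto x_i^p$,
$v\mapsto v^p$, the pair $(B,(d))$ is a prism and $B/d=S$. Its completed perfection
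$B_\infty$ is faithfully flat over $B$, and $S_\infty=B_\infty/d$ is a perfectoid
quasisyntomic cover of $S$. Hats and formal spectra below refer to the
$(J,v)$-adic topology.

\stmt{Lemma}{The stack $Z^\syn$ has a flat cover by
$Y=\Spf\big(B_\infty[u,t]/(ut-d)\big)^\wedge$ whose \v Cech nerve is classical
and flat over $\ZZ_p$. Moreover:

{\rm (a)} An open substack of $Z^\syn$ containing all Hodge points is $Z^\syn$.

{\rm (b)} Sections of an $F$-gauge over $Z$ have no $p$-torsion. A section is
divisible by $p$ if its value on the prism $B$ is.}

\pf By (F1), $S_\infty^\cN\to S^\cN$ is a flat cover, and the projections in its
\v Cech nerve are flat. Up to the Frobenius automorphism of $B_\infty$, the stack
$S_\infty^\cN$ is the quotient by $\GG_m$ of the $(p,d)$-adic formal spectrum of
$B_\infty[u,t]/(ut-d)$.

Let $f_1,\dots,f_m$ generate $J$. Since $S$ is noetherian, the tower $S/J^n$ is
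pro-isomorphic to the tower of derived quotients by $(f_1^n,\dots,f_m^n)$. So
$Z^\cN\subset S^\cN$ is the subfunctor on which the $f_i$ become nilpotent in
$\pi_0\GG_a^\cN$. Modulo $p$, each $f_i$ is the image in $S_\infty$ of a
Teichm\"uller element $[a_i]\in B_\infty$. The image of that element in
$\GG_a^\cN$ is, up to a power of Frobenius, the Teichm\"uller lift of the function
$[a_i]$. It is nilpotent exactly where this function is. Therefore the preimage of
$Z^\cN$ in our cover is the derived $(J,v)$-adic completion of
$B_\infty[u,t]/(ut-d)$.

This ring is flat over the noetherian $\ZZ_p$-flat ring $B[u,t]/(ut-d)$. So its
derived completion is the classical one and is $\ZZ_p$-flat. The same follows for
the other terms of the \v Cech nerve, which are flat over $Y$.

The underlying space of $Y$ is $\Spec\,(S/J)_\perf[u,t]/(ut)$. A $\GG_m$-stable
open subset containing $\{u=t=0\}$ is the whole space, which gives (a).

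By flatness, (b) can be checked on $Y$. The ring $\cO(Y)/p$ is a completed direct
sum of copies of $\hat B_\infty/p$, indexed by $1,t^i,u^i$. Restriction to
$\{t\ne0\}$ multiplies each summand by a power of $v$, so it is injective. Finally,
the map $\{t\neq0\}\to Z^\syn$ factors through $\Spf B$.
\qed

Thus $Z^\syn$ is an ordinary formal stack, and linear algebra on it has its usual
meaning. The coordinates $x_i$ will appear only in proofs.

\para{3.3}{The quadratic form.}

Let $f:\fX\to Z$ be the family, and let $K=Rf_*^\syn\cO$. By (F2) and Lemma 3.2(a),
all fibers of $K$ have cohomology only in degrees $0,2,4$. So $K$ is locally a sum
of shifted vector bundles. Its cohomology sheaves $\cH^0=\cO$, $\cH^2$, $\cH^4$ are
$F$-gauges, and they commute with morphisms of charts.

The line bundle $\cH^4\{2\}$ has weight $0$, so it is a lisse sheaf of rank one.
The class $c_2(T_{\fX/Z})$ gives a section of it. At each geometric point this
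section is $24$ times the class of a point, which is a generator. Dividing by $24$,
we get a canonical isomorphism $\cH^4\simeq\cO\{-2\}$.

Put $\cH=\cH^2\{1\}$. Its weights are $1,0,-1$, with multiplicities $1,20,1$. Its
slopes are $-1/h,\,0,\,1/h$, with multiplicities $h,\,22-2h,\,h$ (\cite{I1}, II.7.2).
The cup product is a symmetric pairing $\langle\ ,\ \rangle:\cH\otimes\cH\to\cO$.

\stmt{Proposition}{This pairing is perfect. It is the bilinear form of a unique
quadratic form $q$ on $\cH$.}

\pf The pairing is perfect at the Hodge points by Serre duality, hence everywhere.
We must show that the section $x\mapsto\langle x,x\rangle$ of
$\mathrm{Sym}^2(\cH^\vee)$ is divisible by $2$. So let $p=2$, and let $E^i$ be the
value of $\cH^i$ on $B$. By Lemma 3.2(b), it suffices to show that the cup product
$E^2/2\times E^2/2\to E^4/2$ is alternating. We may check this over the domain
$(B/2)[1/v]$.

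Over this ring the Frobenius maps are isomorphisms. So the two modules and the
pairing come from \'etale $\FF_2$-local systems with a symmetric pairing, and it is
enough to examine one stalk. Choose a closed point of $Z$. By \cite{D}, the
geometric fiber there has a projective lifting over the ring of integers
$\cO_{\mathbf C}$ of $\mathbf C=\mathbb C_2$. Since $Z$ is a chart, the lifting
comes from a continuous map $S\to\cO_{\mathbf C}$. Extend this map to $S_\infty$,
and hence to a map of prisms $B\to A_{\inf}(\cO_{\mathbf C})$. By the \'etale
comparison theorem (\cite{BS}, Thm.~1.8), the stalks at the resulting
$\mathbf C^\flat$-point are $H^i_{et}(\fX_{\mathbf C},\FF_2)$, with the cup
product. This is alternating on $H^2$, because the K3 lattice is even.
\qed

\para{3.4}{The slope filtration.}

The next proof adapts the exterior power argument of Katz \cite{K}.

\stmt{Proposition}{There is a canonical subbundle $\cA\subset\cH$ of rank $h$, with
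weights $1,0,\dots,0$ and slope $-1/h$, on which $q$ vanishes. One has
$\cH/\cA^\perp=\cA^\vee$, and $\cL:=\cA^\perp/\cA$ equals $L\otimes\cO$ for a
lattice $L$ of rank $22-2h$. These objects commute with morphisms of charts.}

\pf The weight $1$ occurs once in $\cH$, so every $\wedge^j\cH$ has weights $\le1$.
Hence $\cE=(\wedge^h\cH)\{-1\}$ has weights $\le0$. At each geometric point its
slope $0$ part has rank one: it is the top exterior power of the slope $-1/h$ part
of $\cH$, twisted by $\{-1\}$.

On perfect $S/J$-algebras, $(E_\perf/p^n)^{\varphi=1}$ is defined by successive
Artin--Schreier equations, so it is represented by an affine \'etale scheme. All
its geometric fibers are isomorphic to $\ZZ/p^n$, so it is finite \'etale. In the
limit we get a lisse sheaf $D$ of rank one. By Lemma 2.2, applied to
$D^\vee\otimes\cE$, the inclusion of $D$ in $E_\perf$ comes from a unique map
\[ w: D\otimes\cO\{1\}\to\wedge^h\cH \]
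over $Z^\syn$.

The map $w$ vanishes nowhere. Indeed, over $\kappa$ a generator $e$ of $D$ satisfies
$\varphi e=e$ and $e\notin pE$. The weight $0$ part of the fiber of $\cE$ at the
Hodge point is $E/(\Fil^1E+pE)$. Since $\varphi(\Fil^1E+pE)\subset pE$, the image of
$e$ there is not zero. Now apply Lemma 3.2(a).

The Pl\"ucker relations for $w$ say that a certain section of
\[ D^{\otimes-2}\otimes(\wedge^{h-1}\cH\otimes\wedge^{h+1}\cH)\{-2\} \]
is zero. This $F$-gauge has weights $\le0$, and $w$ is decomposable in the
$F$-isocrystal at each geometric point. So the relations hold by Lemma 2.2. Thus
$w$ defines a subbundle $\cA$ of rank $h$ and slope $-1/h$, whose determinant has
weight $1$. This forces the weights of $\cA$ to be $1,0,\dots,0$.

Next, $\mathrm{Sym}^2(\cA^\vee)$ has weights $\le0$ and slope $2/h$, so $q|_\cA=0$
by Lemma 2.2. The weight $-1$ occurs in $\cH/\cA^\perp=\cA^\vee$. Hence $\cL$ has
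weight $0$. It inherits a quadratic form with perfect pairing, and (F4) gives $L$.
Finally, $D$ and $w$ commute with morphisms of charts by construction.
\qed

\head{4. The Serre--Tate theorem}

\para{4.1}{The Brauer groups.}

Put $\Phi=\cG(\cA)$ and $\Psi=\cG(\cA^\perp)$. By (F4), $\Phi$ is a one-dimensional
formal group of height $h$, and $\Psi$ is an extension as in (4). Recall that the
formal Brauer group is the functor
$\widehat{\rm Br}(C)=H^2_{et}(\fX_C,1+\mathfrak n\cO)$, where $\mathfrak n$ is the
nilradical of $C$. It is a one-dimensional formal Lie group (\cite{AM}). Over
artinian rings the next lemma has a crystalline counterpart in \cite{NO}, \S3.

\stmt{Lemma}{There are canonical isomorphisms $R^2f_{\fl*}\,\mu_{p^\infty}\simeq\Psi$
and $\widehat{\rm Br}\simeq\Phi$. That is, $\Phi$ and $\Psi$ are the formal Brauer
group and the enlarged formal Brauer group of $\fX$.}

\pf The complex $K\{1\}$ has a filtration with graded pieces
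\[ \cO\{1\},\qquad \cA^\perp[-2],\qquad \cA^\vee[-2],\qquad \cO\{-1\}[-4]. \]
For any $\Spec C\to Z$, the last two have no cohomology on $C^\syn$, by Lemma 2.2.
So (F3) and (F4) give an exact sequence
\[ H^2_\fl(C,\mu_{p^n})\to H^2_\fl(\fX_C,\mu_{p^n})\to\Psi[p^n](C)\to
H^3_\fl(C,\mu_{p^n}). \]
Sheafifying gives the first isomorphism.

Since $p$ is nilpotent in $C$, we have $1+\mathfrak n\cO\subset\mu_{p^\infty}$. This
gives a homomorphism $\widehat{\rm Br}\to\Psi$, which lands in the formal completion
$\Phi$. It is injective on points with values in $C=\kappa[\epsilon]$. Indeed
$H^2_\fl(C,\mu_{p^n})=0$, and $H^2(\fX_C,1+\epsilon\cO)\to H^2(\fX_C,\GG_m)$ is split
injective when $\fX_C$ is the constant family. So the homomorphism is an isomorphism
on Lie algebras at every geometric point, and hence an isomorphism.
\qed

\para{4.2}{The torsor of splittings.}

Give $\cH_0=\cA\oplus\cL\oplus\cA^\vee$ the quadratic form
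$(a,l,\xi)\mapsto\xi(a)+q(l)$ and the filtration $\cA\subset\cA\oplus\cL$. Let
$\cI\to Z^\syn$ be the scheme of isometries $\cH_0\to\cH$ that respect the
filtrations and are the identity on the graded pieces. Let $\cU$ be the group scheme
of such isometries $\cH_0\to\cH_0$.

Then $\cI$ is a $\cU$-torsor. To find a local section, split $\cH\to\cA^\vee$ by a
linear map $s$. Write the quadratic form $q\circ s$ as $\xi\mapsto\xi(b(\xi))$ with
$b:\cA^\vee\to\cA$ linear. Then $s-b$ is an isotropic splitting. The orthogonal
complement of $\cA\oplus(s-b)\cA^\vee$ maps isomorphically onto $\cL$.

For a smooth affine $\cY\to Z^\syn$, let $\Gamma(\cY)$ be the functor that sends
$\Spec C\to Z$ to the space of sections of $\cY$ over $C^\syn$.

\stmt{Proposition}{One has $\Gamma(\cU)=N$, and $P:=\Gamma(\cI)$ is an $N$-torsor.
The $p$-divisible group associated with $(\Phi,L,P)$ is $\Psi$.}

\pf View $x\in\cA\otimes\cL$ as a map $\cA^\vee\to\cL$, with transpose
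$x^*:\cL\to\cA$. The elements of $\cU$ are the maps
\[ a\mapsto a,\qquad l\mapsto l+x^*l,\qquad \xi\mapsto\xi-x\xi+y\xi, \]
where $y:\cA^\vee\to\cA$ satisfies $\xi(y\xi)+q(x\xi)=0$. The product of $(x,y)$ and
$(x',y')$ is $(x+x',\,y+y'-x^*x')$. Choose $c$ locally as in \S2.3 and put
\[ z_c(\xi,\eta)=\eta(y\xi)+c(x\xi,x\eta). \]
The condition on $y$ says exactly that $z_c$ is an alternating form on $\cA^\vee$,
that is, a section of $\wedge^2\cA$. The coordinate $z_c$ of a product is
\[ z_c(\xi,\eta)+z'_c(\xi,\eta)+c(x\xi,x'\eta)-c(x\eta,x'\xi). \]
This is the law (2). Replacing $c$ by $c+e$ adds $e(x\xi,x\eta)$ to $z_c$, which is
the rule (3). By (F4), the sections of $\cA\otimes\cL$ and $\wedge^2\cA$ are
$T_p\Phi\otimes L$ and $T_p\Theta$. Hence $\Gamma(\cU)=N$.

Let $\cV$ be an $F$-gauge over $C$ with weights in $\{0,1\}$. A $\cV$-torsor on
$C^\syn$ is the fiber over $1$ in an extension $0\to\cV\to\cV'\to\cO\to0$. By (F4),
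its functor of sections is the fiber over $1$ of $T_p\cG(\cV')\to\ZZ_p$, which is an
affine faithfully flat $C$-scheme.

Apply this first to the $\cA\otimes\cL$-torsor $\bar\cI=\cI/\wedge^2\cA$. Then apply
it to the pull-back of the $\wedge^2\cA$-torsor $\cI\to\bar\cI$ along the universal
section of $\bar\cI$. We find that $P\to\Gamma(\bar\cI)\to Z$ are affine and
faithfully flat. Since $\Gamma$ preserves products, $P\times N\simeq P\times P$. So
$P$ is an $N$-torsor, and $P/T_p\Theta=\Gamma(\bar\cI)$.

Finally, restriction to $\cL$ identifies $\bar\cI$ with the torsor of splittings of
$\cA^\perp\to\cL$. By (F4), $\Gamma(\bar\cI)$ is the sheaf of splittings of $\Psi$.
\qed

\para{4.3}{The main theorem.}

The triple $(\Phi,L,P)$ is functorial for morphisms of small affine charts. So it is
defined on every chart by gluing. For $\fX\in\sK_h(R)$, factor $\Spec R\to\sK_h$
through a chart and let $\tau(\fX)$ be the pull-back of the triple. By Lemma 3.1,
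two factorizations are dominated by the fiber product of the two charts. This gives
a canonical isomorphism between the two pull-backs, and triple fiber products show
that these isomorphisms are transitive. We obtain functors
$\tau:\sK_h(R)\to\sS_h(R)$ compatible with base change.

\stmt{Theorem}{Let $p$ be any prime and $1\le h\le10$. Let $R'\to R$ be a surjection
with nilpotent kernel between rings in which $p$ is nilpotent, and let
$\fX\in\sK_h(R)$. Then $\tau$ is an equivalence from the groupoid of liftings of
$\fX$ to $R'$ to the groupoid of liftings of $\tau(\fX)=(\Phi,L,P)$ to $R'$.}

\pf By induction we may assume that the kernel has square zero. Liftings of $\fX$
have no automorphisms. Neither do liftings of the triple, by the rigidity of
$p$-divisible groups and Lemma 2.4.

\medskip
(1) {\em Reduction to tangent spaces.} For an $R$-module $I$, let $\mathbf t(I)$ be
the set of isomorphism classes of liftings of $\tau(\fX)$ to $R\oplus I$. The
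corresponding set for $\fX$ is $M\otimes I$, where $M=H^1(\fX,T_{\fX/R})$.

Flat schemes and flat algebraic spaces can be patched over a fiber product of rings
along a nilpotent thickening. A triple consists of flat affine schemes and maps
between them. So both $\sK_h$ and $\sS_h$ take such fiber products of rings to fiber
products of groupoids. The usual consequences follow (\cite{St}, Chapter ``Artin's
Axioms'', condition (RS*)). Namely, $\mathbf t$ is an $R$-linear functor. For
$I=\ker(R'\to R)$, the two sets of liftings are torsors under $M\otimes I$ and
$\mathbf t(I)$; they are not empty because $\fX$ lifts. The map between them is
equivariant for
\[ \tau_I:M\otimes I\to\mathbf t(I). \]
It therefore suffices to prove that $\tau_I$ is bijective for every $I$.

\medskip
(2) {\em The functor $\mathbf t$.} The liftings of $\Psi$ to $R\oplus I$ are
classified by $M'\otimes I$, where $M'=\Lie\Psi\otimes\Lie\Psi^*$ is projective of
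rank $21-h$ (\cite{I2}, Th.~4.4). Here $\Psi^*$ is the dual group.

Suppose a lifting $(\Phi',L',P')$ induces the constant lifting of $\Psi$. Then
$\Phi'$, $L'$ and $P'/T_p\Theta$ are constant, in a unique way. Consider the
isomorphisms from the constant lifting of $P$ to $P'$ that are the identity modulo
$T_p\Theta$. Since $T_p\Theta$ is central, they form a $T_p\Theta$-torsor with a
section over $R$. Conversely, twisting by any such torsor gives a lifting of this
kind. By Lemma 2.4 these torsors are classified by
$\ker(\Theta(R\oplus I)\to\Theta(R))$. So we have an exact sequence, natural in $I$,
\begin{equation}
0\to\Lie\Theta\otimes I\to\mathbf t(I)\to M'\otimes I .
\end{equation}

\medskip
(3) {\em The map $\tau_\kappa$ is injective for every geometric point $R\to\kappa$.}
An element of the kernel gives a K3 surface $\fX'$ over $\kappa[\epsilon]$ whose
triple is pulled back from $\kappa$. Factor $\fX'$ through a chart, and restrict
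$\cH$, $\cA$, $\cL$ to $\kappa[\epsilon]$. By (F4), $\cA$ and $\cL$ are pulled back
from $\kappa$.

The group scheme $N_\kappa$ is integral over $\kappa$, so every $N_\kappa$-torsor has
a $\kappa$-point. Hence the constant torsor $P$ has a section over $\kappa[\epsilon]$.
By the definition of $P$, this is an isomorphism
$\cA\oplus\cL\oplus\cA^\vee\simeq\cH$. So $\cH$ is pulled back from $\kappa$.

It follows that the Hodge filtration of $\fX'$ is constant under the crystalline
identification
\[ H^2_{dR}(\fX'/\kappa[\epsilon])\simeq
H^2_{dR}(\fX_\kappa/\kappa)\otimes\kappa[\epsilon]. \]
The displacement of $\Fil^2$ is the image of the class of $\fX'$ under
\[ H^1(\fX_\kappa,T)\to\Hom\big(H^0(\fX_\kappa,\Omega^2),H^1(\fX_\kappa,\Omega^1)\big), \]
and this map is an isomorphism in every characteristic (\cite{D}, \S2). So the class
of $\fX'$ is zero.

\medskip
(4) {\em Conclusion.} The composites $M\otimes I\to M'\otimes I$ are natural in $I$,
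so they come from a linear map $M\to M'$. By step (3) and the sequence (5), its
kernel at each geometric point has dimension at most $h-1$. Since
$20=(h-1)+(21-h)$, the map $M\to M'$ is surjective. Its kernel $M''$ is projective of
rank $h-1$.

In the same way, the restriction of $\tau_I$ to $M''\otimes I$ comes from a linear map
$M''\to\Lie\Theta$. By step (3) it is injective at every geometric point, so it is an
isomorphism. Comparing (5) with the exact sequence
$0\to M''\otimes I\to M\otimes I\to M'\otimes I\to0$ shows that $\tau_I$ is
bijective.
\qed

\head{5. The structure of $\cM$}

We return to the surface $X/k$ of \S1. Let $\Phi^u$ be the universal deformation of
$\Phi$ over $\cD_{<1}\simeq\Spf W[[t_1,\dots,t_{h-1}]]$, and put
$\Theta^u=\wedge^2\Phi^u$. The lattice $L$ extends uniquely to $\cD_{<1}$. In this
section $N\subset\tilde N$ are the groups attached to $(\Phi^u,L)$.

\para{5.1}{Uniformization.}

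\stmt{Theorem}{There are canonical isomorphisms of formal schemes over $\cD_{<1}$
\[ \cM\simeq\tilde N/N,\qquad \cD_{\le1}\simeq\Phi^u\otimes L, \]
under which $\alpha$ is induced by $(x,z)\mapsto x$. Hence $\alpha$ is a torsor under
the $p$-divisible formal group $\Theta^u$, and it is canonically trivial over the
zero section of $\beta$.}

\pf The sheaf $\tilde N/N$ is a $\Theta^u$-torsor over $\Phi^u\otimes L$. Its
restriction to the zero section is $V_p\Theta^u/T_p\Theta^u=\Theta^u$. Since
$\Theta^u$ is a formal Lie group, a trivialization at the closed point extends over
every infinitesimal neighborhood. So $\tilde N/N$ is the formal spectrum of a power
series ring over $W$. It suffices to compare points with values in an artinian local
$W$-algebra $R$ with residue field $k$.

The group $N_k$ has a single point over every field. So the torsor $P$ of $X$ is
non-empty and radicial over $k$. As $k$ is perfect, $P$ has exactly one $k$-point. By
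Theorem 4.3, an element of $\cM(R)$ is therefore a point of $\cD_{<1}(R)$ together
with an $N_R$-torsor having a section over $k$. By Lemma 2.4 this is an $R$-point of
$\tilde N/N$. The same lemma for $T_p\Phi^u\otimes L$ describes $\cD_{\le1}$. The
description of $\alpha$ follows from Lemma 4.1 and Proposition 4.2.
\qed

Let $H_{<1}\subset H^2_{cris}(X/W)$ be the part of slope less than one, with its
crystalline Frobenius $F$ and with $V=pF^{-1}$. It is the module underlying $\cA$ over
$k$, and $\varphi=F/p$.

\stmt{Corollary}{For every $p$ there is a canonical isomorphism
$\cM^{\circ\circ}\simeq\wedge^2\Phi$. So $\cM^{\circ\circ}$ is a $p$-divisible formal
group of dimension $h-1$, height $h(h-1)/2$ and slope $2/h$. Its covariant
Dieudonn\'e module is $\wedge^2H_{<1}$, with Verschiebung $V\wedge V$ and Frobenius
$p^{-1}F\wedge F$.}

\pf Take the fiber of $\alpha$ at the closed point, which lies on the zero section,
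and apply (F4).
\qed

\para{5.2}{The torsor in terms of a biextension.}

Write $[\ ]$ for the map $V_p\Theta^u\to\Theta^u$. Let $\cB$ be the quotient of
$V_p\Phi^u\times V_p\Phi^u\times\Theta^u$ by the action of
$T_p\Phi^u\times T_p\Phi^u$ in which $(a_0,b_0)$ acts by
\[ (a,b,\theta)\mapsto(a+a_0,\ b+b_0,\ \theta+[a\wedge b_0]). \]
It is a $\Theta^u$-torsor over $\Phi^u\times\Phi^u$. Addition of $(a,\theta)$ for fixed
$b$, and of $(b,\theta)$ for fixed $a$, both pass to the quotient. So $\cB$ is a
biextension; it is the one that Mumford's construction \cite{Mu} attaches to the
wedge pairing. It depends only on $\Phi$.

Suppose that $L$ is constant, for example that $k=\bar k$. A basis $l_i$ identifies
$\cD_{\le1}$ with the $(22-2h)$-fold power of $\Phi^u$. Let $\cB_{ij}$ be the pull-back
of $\cB$ by the $i$-th and $j$-th projections.

\stmt{Proposition}{As a $\Theta^u$-torsor over $\cD_{\le1}$,
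\[ \cM\ \simeq\ \bigotimes_i\cB_{ii}^{\otimes q(l_i)}\ \otimes\
\bigotimes_{i<j}\cB_{ij}^{\otimes\langle l_i,l_j\rangle}, \]
by an isomorphism that depends only on the basis.}

\pf Take $c_{ii}=q(l_i)$, take $c_{ij}=\langle l_i,l_j\rangle$ for $i<j$, and take
$c_{ij}=0$ for $i>j$. By (2), $\tilde N/N$ is the quotient of
$(V_p\Phi^u\otimes L)\times\Theta^u$ by the action
\[ (x,\theta)\mapsto\Big(x+x',\ \theta+\sum_{i,j}c_{ij}[x_i\wedge x'_j]\Big),
\qquad x'\in T_p\Phi^u\otimes L. \]
The torsor $\cB_{ij}$ is the quotient defined by the single cocycle
$[x_i\wedge x'_j]$.
\qed

\para{5.3}{The group law does not extend to $\cM^\circ$.}

Let $k$ be algebraically closed. The orthogonal group $O(L)$ acts on the triple of
$X$, and hence on $\cM$, by $g(x,z)=(gx,z)$. It also acts on $H^2_{cris}(X/W)$,
preserving Frobenius and the cup product. So a structure on $\cM^\circ$ that depends
only on the crystal should be invariant under $O(L)$.

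\stmt{Proposition}{Let $h\ge2$, and let $G\subset O(L)$ be an open subgroup. No
$G$-equivariant morphism $\cM^\circ\times\cM^\circ\to\cM^\circ$ lifts the addition of
$\cD^\circ_{\le1}=\Phi\otimes L$. Also, $\cM^\circ\to\cD^\circ_{\le1}$ has no
$G$-equivariant section.}

\pf We find two points $m,m'$ of $\cM^\circ$ and an element $g\in G$ that fixes both
but fixes no point above $\alpha(m)+\alpha(m')$. This proves both assertions.

Lift $\Phi$ to $W$, and let $\mathbf C$ be a completed algebraic closure of $W[1/p]$.
Choose $\ZZ_p$-independent elements $a,b$ of $T_p\Phi(\cO_{\mathbf C})\simeq\ZZ_p^h$.
By (F4), this module embeds in the $\varphi$-invariants of the realization of $\cA$
over the field $W(\mathbf C^\flat)[1/p]$. The fixed field of $\varphi$ is $\QQ_p$, so
$a$ and $b$ remain independent there. Thus $a\wedge b\neq0$. By (1), it stays non-zero
over the $k$-algebra $C=\cO_{\mathbf C}/p$.

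The lattice $L$ is unimodular of rank at least $2$. So there are $l,l'\in L$ and an
endomorphism $\gamma$ such that $\langle\,\cdot\,,\gamma\,\cdot\,\rangle$ is alternating
and $\langle l,\gamma l'\rangle=1$. For large $n$, the isometry $g=\exp(p^n\gamma)$ lies
in $G$ and is congruent to $1$ modulo $p^n$. Let $m,m'\in\cM^\circ(C)$ be the classes
of $(p^{-n}a\otimes l,0)$ and $(p^{-n}b\otimes l',0)$. They are fixed by $g$, because
$a\wedge a=b\wedge b=0$.

Put $x=p^{-n}(a\otimes l+b\otimes l')$. The action of $g$ commutes with that of
$\Theta$. So if $g$ fixes a point above $\alpha(m)+\alpha(m')$, it fixes the class of
$(x,0)$. Then
\[ (x,0)^{-1}(gx,0)=\big(gx-x,\ -\tfrac12\omega(x,gx)\big) \]
lies in $N(C)$, which forces $\omega(x,gx)\in T_p\Theta(C)$. But
\[ \omega(x,gx)=p^{-2n}\langle l,(g-g^{-1})l'\rangle\,a\wedge b
=2p^{-n}u_n\,a\wedge b \]
with $u_n\in\ZZ_p^\times$. The group $T_p\Theta(C)$ is torsion-free and $p$-adically
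separated, so this is impossible for large $n$.
\qed

\head{6. Remarks}

\noindent{\bf 6.1.}
For odd $p$, the group law in Corollary 5.1 is that of \cite{Y}. Indeed, at a point
$\theta$ of $\cM^{\circ\circ}=\Theta$, the splitting of $\Psi$ gives
$\cH=\cL\oplus\cH'$, where $\cH'$ is an extension of $\cA^\vee$ by $\cA$. The isotropic
splittings of $\cH'$ form a $\wedge^2\cA$-torsor. Its functor of sections is the fiber
of $V_p\Theta\to\Theta$ over $\theta$, so by (F4) the torsor is additive in $\theta$.
The extension $\cH'$ is obtained from it through
$\wedge^2\cA\to\mathcal{H}om(\cA^\vee,\cA)$. Thus addition in $\Theta$ induces the Baer
sum of these extensions, and so of their crystals and Hodge filtrations. That is the
rule by which the sum is defined in \cite{Y}, \S2.3.

\medskip\noindent{\bf 6.2.}
The origin of $\tilde N/N$ is a section of $\beta\alpha:\cM\to\cD_{<1}$ that commutes
with $\mathrm{Aut}(X)$; compare the liftings constructed in \cite{NO}. Let $G$ be any
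subgroup of $\mathrm{Aut}(X)$, and let $R$ be an artinian local $W$-algebra with residue
field $k$. Taking fixed points, we see that $X$ lifts to $R$ with its action of $G$ if
and only if $\Phi$ does.

\medskip\noindent{\bf 6.3.}
For $h=1$ we have $\Theta=0$, and Theorem 5.1 reduces to Nygaard's theorem. The
statement of Theorem 4.3 requires the height of the geometric fibers to be finite and
locally constant, since otherwise $\Phi$ is not a $p$-divisible group. We make no claim
about supersingular surfaces.

\begin{thebibliography}{DvH}

\bibitem[AM]{AM} M. Artin and B. Mazur, Formal groups arising from algebraic
varieties. {\em Ann. Sci. \'Ecole Norm. Sup.} 10 (1977), 87--131.

\bibitem[B]{B} B. Bhatt, {\em Prismatic $F$-gauges}. Lecture notes, Princeton, 2022.

\bibitem[BL]{BL} B. Bhatt and J. Lurie, Absolute prismatic cohomology.
arXiv:2201.06120.

\bibitem[BS]{BS} B. Bhatt and P. Scholze, Prisms and prismatic cohomology.
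{\em Ann. of Math.} 196 (2022), 1135--1275.

\bibitem[CS]{CS} A. Caraiani and P. Scholze, On the generic part of the cohomology of
compact unitary Shimura varieties. {\em Ann. of Math.} 186 (2017), 649--766.

\bibitem[C]{C} C.-L. Chai, Tate-linear formal varieties.
{\em Taiwanese J. Math.} 28 (2024), 211--248.

\bibitem[DvH]{DvH} M. D'Addezio and P. van Hoften, Hecke orbits on Shimura varieties
of Hodge type. arXiv:2205.10344.

\bibitem[D]{D} P. Deligne, Rel\`evement des surfaces K3 en caract\'eristique nulle.
{\em Surfaces alg\'ebriques}, LNM 868, pp. 58--79, 1981.

\bibitem[GM]{GM} Z. Gardner and K. Madapusi, An algebraicity conjecture of Drinfeld
and the moduli of $p$-divisible groups. arXiv:2412.10226.

\bibitem[GL]{GL} H. Guo and S. Li, Frobenius height of prismatic cohomology with
coefficients. arXiv:2309.06663.

\bibitem[Ha]{Ha} D. Hansen, Moduli of local shtukas and Harris's conjecture.
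{\em Tunisian J. Math.} 3 (2021), 749--799.

\bibitem[He]{He} S. M. H. Hedayatzadeh, Exterior powers of Lubin--Tate groups.
{\em J. Th\'eor. Nombres Bordeaux} 27 (2015), 77--148.

\bibitem[Ho]{Ho} S. Hong, On the Hodge--Newton filtration for $p$-divisible groups of
Hodge type. arXiv:1606.06398.

\bibitem[I1]{I1} L. Illusie, Complexe de de Rham--Witt et cohomologie cristalline.
{\em Ann. Sci. \'Ecole Norm. Sup.} 12 (1979), 501--661.

\bibitem[I2]{I2} L. Illusie, D\'eformations de groupes de Barsotti--Tate.
{\em Ast\'erisque} 127 (1985), 151--198.

\bibitem[K]{K} N. Katz, Slope filtration of $F$-crystals.
{\em Ast\'erisque} 63 (1979), 113--163.

\bibitem[Ki]{Ki} W. Kim, On central leaves of Hodge-type Shimura varieties with
parahoric level structure. arXiv:1703.04470.

\bibitem[LZ]{LZ} A. Langer and T. Zink, Grothendieck--Messing deformation theory for
varieties of K3 type. {\em Tunisian J. Math.} 1 (2019), 455--517.

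\bibitem[La]{La} E. Lau, Higher frames and $G$-displays.
{\em Algebra Number Theory} 15 (2021), 2315--2355.

\bibitem[MM]{MM} K. Madapusi and S. Mondal, Perfect $F$-gauges and finite flat group
schemes. arXiv:2509.01573.

\bibitem[MY]{MY} K. Madapusi and A. Youcis, On canonicity for integral models of
Shimura varieties with hyperspecial level. arXiv:2604.06442.

\bibitem[Mo]{Mo} B. Moonen, Serre--Tate theory for moduli spaces of PEL type.
{\em Ann. Sci. \'Ecole Norm. Sup.} 37 (2004), 223--269.

\bibitem[Mu]{Mu} D. Mumford, Bi-extensions of formal groups.
{\em Algebraic Geometry (Bombay, 1968)}, pp. 307--322, 1969.

\bibitem[N]{N} N. O. Nygaard, The Tate conjecture for ordinary K3 surfaces over finite
fields. {\em Invent. Math.} 74 (1983), 213--237.

\bibitem[NO]{NO} N. O. Nygaard and A. Ogus, Tate's conjecture for K3 surfaces of finite
height. {\em Ann. of Math.} 122 (1985), 461--507.

\bibitem[SW]{SW} P. Scholze and J. Weinstein, Moduli of $p$-divisible groups.
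{\em Camb. J. Math.} 1 (2013), 145--237.

\bibitem[SZ]{SZ} A. N. Shankar and R. Zhou, Serre--Tate theory for Shimura varieties of
Hodge type. arXiv:1612.06456.

\bibitem[St]{St} {\em The Stacks Project}. {\tt https://stacks.math.columbia.edu}.

\bibitem[Y]{Y} J.-D. Yu, Local structure of the moduli space of K3 surfaces over finite
characteristic. arXiv:0704.3280.

\end{thebibliography}
\end{document}
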